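# The modular height of the unitary Shimura variety of an arbitrary Hermitian lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E/F$ be a CM extension with $F\neq\mathbb Q$. Let $\Lambda$ be a Hermitian $O_E$-lattice of signature $(m-1,1)$ at one real place and positive definite at the others. We compute the height of the associated Shimura variety with respect to its Hodge bundle. There is no further hypothesis on $E$, on its ramification, on $m$ or on $\Lambda$, and the lattice enters only through its determinant. The main local result expresses logarithmic derivatives of Euler factors as the difference between the heights for the Hodge and the Hodge–Tate integral structures.

## 1. Introduction

### 1.1. The result

Let $F$ be totally real of degree $d\ge2$. Let $E\subset\mathbb C$ be a CM quadratic extension, $\tau$ the inclusion, and $\eta$ the quadratic character. Write $d_E=d_F^2d_{E/F}$ for the absolute value of the discriminant of $E$. The finite $L$-function $L_f(s,\eta^k)=\prod_vL_v(s,\eta^k)$ is $\zeta_F(s)$ when $k$ is even.

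Call a Hermitian $E$-space $V$ of rank $m=n+1$ *admissible* if it has signature $(n,1)$ at $\tau$ and is positive definite at the other real places. Put $q(x)=\langle x,x\rangle$. Let $\Lambda\subset V$ be any $O_E$-lattice. Its Gram determinants generate a fractional ideal $\det\Lambda$ of $F$. Let $X=X_V$ be the Shimura variety of $\mathrm U(V)$ for a neat level $K$ stabilizing $\Lambda$.

Fix a polarized abelian variety $A_0$ with CM by $O_E$, of a type $\Phi\ni\bar\tau$. Over a large number field $E'$, the variety $X$ parametrizes polarized abelian varieties $A$ up to isogeny, with an $E$-action such that
$$\dim\operatorname{Lie}(A)_\sigma=m\,1_\Phi(\sigma)+1_{\sigma=\tau}-1_{\sigma=\bar\tau},$$
and with a $K$-orbit of isometries $V_f\cong\operatorname{Hom}_E(\widehat VA_0,\widehat VA)$; see [RSZ]. The Hodge bundle $L$ is defined by
$$L^{-1}=\operatorname{Lie}(A)_\tau\otimes\operatorname{Lie}(A_0^\vee)_\tau ,$$
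where $a\in E$ acts on $A_0^\vee$ by $a^\vee$. At each complex place, $L^{-1}$ is a negative line in a Hermitian space and has the metric $\|y\|^2=|q(y)|$.

Let $A_\Lambda$ be the member of the isogeny class with Tate module $\Lambda\otimes\widehat TA_0$. Some $\operatorname{Lie}(A)_\sigma$ vanishes, so no toric degeneration is possible. Hence $A_\Lambda$ extends to an abelian scheme $\mathcal A_\Lambda$ on a projective $O_{E'}$-model of $X$.

A superscript such as $\operatorname{Lie}^\tau$ or $\operatorname{Lie}^{\tau,\bar\tau}$ denotes the saturated subsheaf with the indicated generic eigenspaces. After blowing up in closed fibres, these are subbundles. Define
$$\mathcal L_\Lambda^{-1}=\operatorname{Lie}(\mathcal A_\Lambda)^\tau\otimes\operatorname{Lie}(\mathcal A_0^\vee)^\tau .$$
Define $\mathcal L'_\Lambda$ in the same way, with the first factor replaced by the image sheaf
$$\mathcal I=\sum_{a\in O_E}(a-\bar\tau(a))\operatorname{Lie}(\mathcal A_\Lambda)^{\tau,\bar\tau}.$$
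The two bundles agree away from $d_{E/F}$. For a cycle $Z$ of pure dimension $j$ on $X$, put
$$h(Z,\bar{\mathcal L})=\frac{\widehat{\deg}(\bar{\mathcal L}^{\,j+1}\mid Z)}{[E':E]\,\deg(L^j\mid Z)} .$$
This is the normalization of [G2, G3]. It does not depend on $E'$ or on further blow-ups.

**Theorem A.** *For every $E/F$ as above, every admissible $V$ of rank $m\geq1$ and every lattice $\Lambda\subset V$,*
$$h(X,\bar{\mathcal L}'_\Lambda)=\log N(\det\Lambda)-\sum_{k=1}^m\Big(2\frac{L_f'}{L_f}(1-k,\eta^k)+d\,H_{k-1}\Big),\tag{1.1}$$
*where $H_j=1+\frac12+\dots+\frac1j$ and $H_0=0$. The height $h(X,\bar{\mathcal L}_\Lambda)$ is the same for even $m$, and is smaller by $\log d_{E/F}$ for odd $m$. Every geometric connected component of $X$ has these same heights.*

Let $\psi=\Gamma'/\Gamma$ and let $\gamma$ be Euler's constant. By the functional equation,
$$\begin{aligned}\Upsilon_k&:=-2\frac{L_f'}{L_f}(1-k,\eta^k)-dH_{k-1}+(-1)^k\log d_{E/F}\\&\;=2\frac{L_f'}{L_f}(k,\eta^k)+d\psi(k)+\log d_E-d(\gamma+2\log2\pi).\end{aligned}\tag{1.2}$$
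The assertion for $\mathcal L_\Lambda$ therefore reads
$$h(X,\bar{\mathcal L}_\Lambda)=\log N(\det\Lambda)+\Upsilon_1+\dots+\Upsilon_m.\tag{1.3}$$

### 1.2. Earlier results

For $F=\mathbb Q$, odd discriminant and self-dual lattices, arithmetic volumes were computed by Howard [Ho] and Bruinier–Howard [BH]. We do not treat $F=\mathbb Q$. The case $m=1$ of Theorem A is a form of the averaged Colmez formula [AGHM, YZ]. Yuan [Yu] computed the heights of quaternionic Shimura curves over every $F$.

For unitary groups over $F\ne\mathbb Q$, the best results are due to Guo: [G2, Theorems 1.1 and 1.2] for CM points and curves, and [G3, Theorem 1.1] in higher dimension. His later paper [G4] treats more general CM points on the same varieties. These works assume all of the following.

- $E$ is Galois over $\mathbb Q$ or contains an imaginary quadratic field.
- Every dyadic place of $F$ splits in $E$, and no place of $F$ ramifies both over $\mathbb Q$ and in $E$.
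- $\Lambda$ is self-dual at unramified places. Almost self-dual lattices are allowed for curves only.
- $\Lambda$ is $\varpi$-modular or almost $\varpi$-modular at ramified places.

These conditions exclude most Hermitian spaces. For example, for even $m$ the lattices of [G3] exist only when $m/2$ and $d$ are both odd [G1, Lemma 2.3].

**Theorem A removes all four conditions, in every dimension.** It allows wild ramification, spaces that are not quasi-split at finite places, and lattices of any Jordan type. It also shows that bad primes produce no correction beyond $\det\Lambda$.

For Guo's standard lattices, $N(\det\Lambda)=d_{E/F}^{\lfloor m/2\rfloor}$. In [G2, Theorem 1.2] there is an extra factor $d_{\mathbb B}$. Substitution in (1.1) gives exactly his values. For even $m$ his bundle is $\mathcal L_\Lambda$; for odd $m$ he uses the reflexive hull of $\mathcal I$ on a smooth model. We use none of the results of [G1–G4].

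The summands in (1.1) are the constants in the conjecture of Maillot–Rössler [MR].

### 1.3. Method

Section 3 compares $\mathcal L_\Lambda$ with the integral structure given by the Hodge–Tate period map, which goes back to Scholze [Sc] and Pilloni–Stroh [PS]. The difference of heights is a sum of logarithmic derivatives of Euler factors. This is a higher-dimensional version of Colmez's local period calculation [Co]. The role of Frobenius is analogous to its role for shtukas in [FYZ]. It follows that the dependence on $\Lambda$ is the one stated.

Sections 4 and 5 show that the error in (1.3) is an affine function of $m$. As in [Hö, BH, G3], we use induction on special divisors. We take a large average of them, in the spirit of Weil's induction for Tamagawa numbers. With Hodge–Tate metrics at small primes, no description of bad reduction is needed.

Section 6 deduces the cases $m=1,2$ from [YZ] and [Yu].

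## 2. Conventions

We enlarge $E'$ freely. A finite place $\nu$ of $E'$ above a place $w$ of $E$ has weight $\epsilon_\nu=[E'_\nu:E_w]/[E':E]$, and its absolute value extends the normalized one on $E_w$. Each complex embedding has weight $1/[E':E]$.

A *real section* of $L$ is a formal product $\varsigma=\prod\varsigma_i^{r_i}$ of rational sections, with $r_i\in\mathbb R$ and $\sum r_i=1$. Put $u_\nu=-\log\|\varsigma\|_\nu$. If $\operatorname{div}\varsigma$ meets $Y$ properly, then
$$h(Y)=h(\operatorname{div}\varsigma|_Y)+\sum_\nu\epsilon_\nu\int u_\nu\,d\mu_{Y,\nu}.\tag{2.1}$$
Here $\mu_{Y,\nu}$ is the curvature measure, normalized to have mass one. At a finite place it is supported on the divisorial points of a model of $Y$.

The eigenspaces of $H_1^{\rm dR}(A)$ are flat. The Hodge filtration and the polarization therefore give, modulo numerical equivalence on $X$,
$$\operatorname{ch}(\operatorname{Lie}(A)_\sigma)=m\,1_\Phi(\sigma)+1_{\sigma=\tau}\,e^{-L}-1_{\sigma=\bar\tau}\,e^{L}.\tag{2.2}$$

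Suppose that $p$ is odd and unramified in $E$, that $\Lambda_p$ is self-dual, and that $K_p$ is its stabilizer. Then the moduli problem gives a smooth projective model at $p$ [Ko], on which $\mathcal L_\Lambda$ is a line bundle. It is relatively ample, since by (2.2) its square is numerically equivalent to $\det\operatorname{Lie}(\mathcal A_\Lambda)^{-1}$.

An admissible subspace $W\subset V$ gives a finite map $X_W\to X_V$. On $X_W$, the variety $A$ is isogenous to $A_W\times(W^\perp\otimes A_0)$, and $L$ pulls back to the Hodge bundle. We write $\Lambda_W=\Lambda\cap W$.

## 3. Hodge–Tate metrics and Euler factors

Fix a finite place $\nu\mid w\mid v\mid p$ and a corresponding embedding $E'\subset C=\mathbb C_p$. Let $O=O_{E_w}$, with uniformizer $\varpi$ and residue cardinality $Q=p^f$. Everything in this section applies separately to each geometric component of $X$.

### 3.1. Lattices on models

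Let $X_\infty$ be the perfectoid limit over $K_p$ of the varieties $X_C$ [Sc, Theorem IV.1.1]. A *model* is a normal projective flat model $\mathcal X$ of one of these varieties, over the integers of a finite extension of $E'_\nu$. By Raynaud's theory, the ringed space $(X_\infty,\mathcal O^+/p^N)$ is the projective limit of the schemes $\mathcal X/p^N$. So any finite diagram of finitely presented $\mathcal O^+/p^N$-modules descends to a model, and so does local freeness.

A *lattice* in an algebraic vector bundle is a locally free $\mathcal O^+$-submodule that generates its pullback to $X_\infty$. It lies between two multiples of a lattice coming from a model. It is thus determined by a finitely presented torsion module, and descends to a vector bundle on a model. We always pass to a model on which the finitely many objects under discussion are defined.

Put $\mathsf F=\operatorname{div}\varpi$. Normalize vertical intersection numbers by $\langle\mathsf F\cdot L^n\rangle=\log Q$. If $\mathcal L_1=\mathcal L_2+D$ are two models of $L$, put
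$$\mathcal E_\nu(\mathcal L_1,\mathcal L_2)=\langle\mathcal L_1^m-\mathcal L_2^m\rangle .$$
Here and below, such an expression is expanded so that every term has a vertical factor. Replacing $\mathcal L_2$ by $\mathcal L_1$ at $\nu$ increases $h(X)$ by $\epsilon_\nu\mathcal E_\nu$. We write $\equiv$ for equality after intersecting with arbitrary line bundles on arbitrary models.

Fix a basis of $\Lambda_w$ and a nowhere vanishing map
$$s:L^{-1}\longrightarrow V_w\otimes_\tau\mathcal O=\mathcal O^m$$
on $X_\infty$. A lattice $\mathcal K\subset\mathcal O^m$ defines a model of $L$ by $\mathcal L_{\mathcal K}^{-1}=s^{-1}(\mathcal K)$. Let $\mathcal L_{\rm st}$ correspond to the standard lattice $(\mathcal O^+)^m$.

The stalks of $\mathcal O^+$ are valuation rings after completion, so the coordinate flag induces a flag of subbundles of $\mathcal K$. Its graded pieces are $\mathcal O(D_i)$ for vertical Cartier divisors $D_i=D_i(\mathcal K)$. Put $P_k(\mathcal K)=\sum_iD_i^k$.

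**Lemma 3.1.** *We have $\big\langle\prod_i(\mathcal L_{\mathcal K}+D_i)-\mathcal L_{\rm st}^m\big\rangle=0$. In particular, if $P_k(\mathcal K)\equiv k\,b_k\,\mathsf F\,(-L)^{k-1}$ for $1\le k\le m$, then*
$$\mathcal E_\nu(\mathcal L_{\mathcal K},\mathcal L_{\rm st})=-(b_1+\dots+b_m)\log Q.\tag{3.1}$$

*Proof.* Scaling $\mathcal K$ does not change $\mathcal L_{\mathcal K}+D_i$, so assume $\mathcal K\subset(\mathcal O^+)^m$. Adjoin the coordinate vectors one at a time. It suffices to compare two consecutive lattices $\mathcal K\subset\mathcal K'$. Their quotient is $\mathcal O_\Delta$ for an effective vertical divisor $\Delta$. Their graded divisors agree except at one index $i$, where they are $-\Delta$ and $0$.

Put $U(t)=\prod_{j\ne i}(t+D_j)$. Write $\mathcal L_{\mathcal K'}=\mathcal M$ and $\mathcal L_{\mathcal K}=\mathcal M+D$. We use $s$ only modulo a high power of $p$, so we may work on a model.

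The map $s$ embeds $\mathcal M^{-1}|_D$ in $\mathcal O_\Delta$. Hence $\Delta=D+D'$ with $D'$ effective, and $\mathcal M|_D\cong\mathcal O(D')|_D$. On $D'$, the subbundle $\mathcal M^{-1}\subset\mathcal K'$ lies in the kernel of $\mathcal K'|_{D'}\to\mathcal O_{D'}$. This kernel has rank $n$. Its twist by $\mathcal M$ has a nowhere vanishing section and top Chern class $U(\mathcal M)$. Thus
$$D\cdot(\mathcal M-D')\equiv0,\qquad D'\cdot U(\mathcal M)\equiv0 .$$
The difference of the two products is
$$(\mathcal M-D')\big(U(\mathcal M+D)-U(\mathcal M)\big)-D'\,U(\mathcal M),$$
which therefore has degree zero.

For the second assertion, $\mathsf F$ times a vertical divisor is $\equiv0$. By Newton's identities, the $k$-th elementary symmetric function of the $D_i$ is then $\equiv b_k\mathsf FL^{k-1}$. Now expand the product. ∎

**Lemma 3.2.** *If $\mathcal K\subset\mathcal K'$ and $\mathcal Q=\mathcal K'/\mathcal K$ is locally free over $\mathcal O^+/\varpi^\epsilon$, with $\epsilon\in\mathbb Q_{>0}$, then*
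$$P_k(\mathcal K')-P_k(\mathcal K)\equiv k!\,\epsilon\,\mathsf F\operatorname{ch}_{k-1}(\mathcal Q).$$

*Proof.* Compute the localized Chern character of $[\mathcal K\to\mathcal K']$ in two ways [Fu, §§18.1, 20.1]. By additivity along the flag, it is $\sum_i(e^{D_i(\mathcal K')}-e^{D_i(\mathcal K)})$. The complex also resolves a vector bundle on the divisor $\epsilon\mathsf F$, whose normal bundle is trivial. So it is $\epsilon\mathsf F\operatorname{ch}(\mathcal Q)$. ∎

### 3.2. Breuil–Kisin–Fargues modules

Let $G=\mathcal A_\Lambda[w^\infty]$. Choose generators of $T_wA_0$ and of $\operatorname{Lie}(\mathcal A_0^\vee)^\tau\otimes O_C$. On $X_\infty$ we then have $T_pG=\Lambda_w$ and $\mathcal L_\Lambda^{-1}=(\operatorname{Lie}G)^\tau$.

On a small affinoid perfectoid open $\operatorname{Spa}(R,R^+)$, put $\mathbb W=O\otimes_{\mathbb Z_p}W(R^{\flat+})$. Let $\phi$ be Frobenius on the second factor, $\theta$ Fontaine's map, and $\mu=[\varepsilon]-1$. For $\sigma:E_w\to C$, the kernel of $\sigma\otimes\theta:\mathbb W\to R^+$ is generated by a nonzerodivisor $\xi_\sigma$ defined over $O_C$.

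Covariant Dieudonné theory [SW2, Theorem 17.5.2] gives functorial finite projective modules $M\subset\phi(M)$ with
$$\phi(M)/M=\operatorname{Lie}G,\qquad\Lambda_w\otimes_O\mathbb W\subset M\subset\phi^{-1}(\mu)^{-1}\Lambda_w\otimes_O\mathbb W.\tag{3.2}$$
The last two inclusions come from the homomorphisms $\mathbb Q_p/\mathbb Z_p\to G\to\mu_{p^\infty}$. The modules are projective over $\mathbb W$, because the de Rham realization $\phi(M)\otimes_\theta R^+$ is locally free over $O\otimes R^+$ [RZ, 3.23(c)].

Order the embeddings $\sigma_1,\sigma_2,\dots$ of $E_w$, with $\sigma_1=\tau$. On a large model, the $(\operatorname{Lie}G)^{\sigma_1,\dots,\sigma_j}$ form a flag of subbundles. Its graded pieces $\operatorname{gr}_\sigma$ are models of $\operatorname{Lie}(A)_\sigma$. Let
$$M=M_0\subset M_1\subset\dots\subset\phi(M)$$
be the preimages. Each $M_j$ is projective, because $\operatorname{gr}_\sigma$ is projective over $\mathbb W/\xi_\sigma$.

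For $r\ge0$ put
$$\theta_r=\tau\otimes(\theta\circ\phi^{-r}),\qquad\mathcal K_r=M\otimes_{\mathbb W,\theta_r}R^+.$$
These modules glue to lattices on $X_\infty$. By (3.2),
$$(\mathcal O^+)^m\subset\mathcal K_r\subset(\zeta_{p^{r+1}}-1)^{-1}(\mathcal O^+)^m.\tag{3.3}$$
Multiplication by $\xi_\tau$ gives an exact sequence of locally free $R^+$-modules
$$0\to M_1/M\to M/\xi_\tau M\to M_1/\xi_\tau M_1\to M_1/M\to0 .$$
So $(\operatorname{Lie}G)^\tau=M_1/M$ is a subbundle of $\mathcal K_0$. From now on $s$ is this inclusion. Then
$$\mathcal L_\Lambda=\mathcal L_{\mathcal K_0}.\tag{3.4}$$
The usual Hodge–Tate map is induced by multiplication by $\mu$. Hence $s$ is a nonzero constant multiple of it, and the image of $s$ is the Hodge–Tate line.

For an embedding $\sigma$ of $E$ inducing $w$, let $z_k(\sigma)=\sum p^{-rk}$. The sum is over those $r\geq1$ for which $\sigma=\tau^{p^r}$ on the residue field of $O$. For other embeddings put $z_k(\sigma)=0$. Let $c=\sum_{\sigma\in\Phi}z_1(\sigma)\in\mathbb Q$.

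Define the *Hodge–Tate metric* $\mathcal L_\Lambda^{\rm HT}$ to be $\mathcal L_{\mathcal K}$ for $\mathcal K=\varpi^{-c}(\mathcal O^+)^m$. The choices in its definition matter only up to units. So it is Galois invariant and is a model metric at level $K$.

**Theorem B.**

1. *The metric $\mathcal L^{\rm HT}_\Lambda$ is semipositive and invariant under prime-to-$p$ Hecke correspondences. It restricts to $\mathcal L^{\rm HT}_{\Lambda_W}$ on $X_W$.*
2. *The logarithm of its ratio to the metric of $\mathcal L_\Lambda$ is at most $2d\log p/(p-1)$ in absolute value.*
3. *For $\Lambda\subset\Lambda'$ we have $\mathcal E_\nu(\mathcal L^{\rm HT}_\Lambda,\mathcal L^{\rm HT}_{\Lambda'})=\log[\Lambda'_w:\Lambda_w]$.*
4. *The number $\mathcal E_\nu(\mathcal L_\Lambda,\mathcal L_\Lambda^{\rm HT})$ is independent of $\Lambda$, and*
$$\sum_{\nu\mid v}\epsilon_\nu\,\mathcal E_\nu(\mathcal L_\Lambda,\mathcal L^{\rm HT}_\Lambda)=2\sum_{k=1}^m\frac{L_v'}{L_v}(k,\eta^k).$$

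*Proof.* The normalized coordinates of $s$ generate $\mathcal L^{\rm HT}_\Lambda$ on the special fibre, which gives semipositivity. The map $s$ is compatible with isogenies and products, and $c$ does not depend on $V$. This proves (1).

Part (2) follows from (3.3) and $0\le c\le\operatorname{ord}_w(p)/(p-1)$. Part (3) is Lemma 3.1 for constant lattices.

For (4), let $r\ge1$. Since $\phi(M)\otimes_{\theta_r}R^+=\mathcal K_{r-1}$, the $M_j$ give a chain of lattices from $\mathcal K_r$ to $\mathcal K_{r-1}$. Its quotients are $\operatorname{gr}_\sigma\otimes_{\mathbb W,\theta_r}R^+$.

The element $\theta_r(\xi_\sigma)$ is a unit unless $\sigma=\tau^{p^r}$ on the residue field. In that case it is a unit times $\tau(\varpi)-\sigma(\varpi)^{1/p^r}$. The quotient is then locally free over $\mathcal O^+/\varpi^{1/p^r}$, and its $r$-th Frobenius pullback is the reduction of $\operatorname{gr}_\sigma$. Frobenius multiplies $\operatorname{ch}_{k-1}$ by $p^{k-1}$. So Lemma 3.2 gives
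$$P_k(\mathcal K_{r-1})-P_k(\mathcal K_r)\equiv k!\,p^{-rk}\,\mathsf F\sum_{\sigma=\tau^{p^r}}\operatorname{ch}_{k-1}(\operatorname{gr}_\sigma).\tag{3.5}$$

We claim that $D_i(\mathcal K_r)=Q\,D_i(\mathcal K_{r+f})$ for large $r$. Locally let $g$ be the matrix expressing the basis of $\Lambda_w$ in a basis of $M$. The divisor $D_1+\dots+D_i$ of $\mathcal K_r$ is cut out by the maximal minors of the first $i$ columns of $\theta_r(g)$. By (3.3), for large $r$ this ideal contains $\varpi^{1/2}$, so it is determined modulo $\varpi$. The claim follows because $\theta_r$ is congruent to $\theta_{r+f}^{\,Q}$ modulo $\varpi$.

Thus $P_k(\mathcal K_r)$ tends to zero numerically. Sum (3.5) over $r$. Intersection numbers with $\mathsf F$ are computed on the generic fibre, so (2.2) applies. We find that $\mathcal K_0$ satisfies the hypothesis of (3.1), with
$$b_k=mc\,1_{k=1}+z_k(\tau)+(-1)^kz_k(\bar\tau).$$
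For $\varpi^{-c}(\mathcal O^+)^m$ only the first term is present. Therefore
$$\mathcal E_\nu(\mathcal L_\Lambda,\mathcal L_\Lambda^{\rm HT})=-\log Q\sum_{k=1}^m\big(z_k(\tau)+(-1)^kz_k(\bar\tau)\big).$$
Now $z_k(\tau)=1/(Q^k-1)$. The number $(Q^k-1)z_k(\bar\tau)$ equals $0$, $Q^{k/2}$ or $1$, according as $v$ is split, inert or ramified. Summing over $w\mid v$, the $k$-th term becomes, respectively,
$$-\frac{2\log Nv}{Nv^k-1},\qquad-\frac{2(-1)^k\log Nv}{Nv^k-(-1)^k},\qquad-\frac{(1+(-1)^k)\log Nv}{Nv^k-1}.$$
In each case this is $2(L_v'/L_v)(k,\eta^k)$. ∎

**Corollary 3.3.** *The number*
$$\delta(V)=h(X,\bar{\mathcal L}_\Lambda)-\log N(\det\Lambda)-\sum_{k=1}^m\Upsilon_k$$
*is independent of $\Lambda$ and $K$, and can be computed on any geometric component of $X$. Moreover,*
$$h(X,\bar{\mathcal L}'_\Lambda)-h(X,\bar{\mathcal L}_\Lambda)=1_{m\text{ odd}}\log d_{E/F}.$$

*Proof.* Independence of $K$ is the projection formula. By Theorem B(3) and (4), passing from $\Lambda'$ to $\Lambda\subset\Lambda'$ increases the height of every component by $\log[\Lambda':\Lambda]$. It increases $\log N(\det)$ by the same amount. A Hecke translation $g$ carries any component to any other and replaces $\Lambda$ by $g\Lambda$, which has the same determinant. This proves the first statement.

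For the second, let $w$ be ramified over $F$, with relative different $(\varpi^e)$. Order the embeddings starting with $\bar\tau,\tau$. Then $M_2/M_1=\varpi^{-e}\mathcal I$. The proof of (3.4) identifies this with $s^{-1}(\mathcal K')$, where $\mathcal K'=M_1\otimes_{\theta_0}R^+$.

We have $\mathcal K'/\mathcal K_0=\operatorname{gr}_{\bar\tau}/\varpi^e$. By Lemma 3.2, passing to $\mathcal K'$ increases $b_k$ by $e(m1_{k=1}+(-1)^k)$. Multiplying the inverse line bundle by $\varpi^e$ increases the height by $me\log Q$. The net change is $-e\log Q\sum_{k\le m}(-1)^k$. Summing over $w$ gives the result. ∎

It remains to prove that $\delta=0$.

## 4. The support of the Hodge–Tate measure

Keep $\nu$ fixed, assume $m\ge2$, and let $K_p$ be a sufficiently small principal congruence subgroup. Reduction of $s$ gives a morphism $\bar\pi$ from the reduced special fibre of a model to $\mathbb P(\Lambda_w\otimes_O\bar{\mathbb F}_p)$. On that fibre $\mathcal L^{\rm HT}_\Lambda=\bar\pi^*\mathcal O(1)$.

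Let $\Sigma_\nu$ be the set of points of the Berkovich space $X_C^{\rm an}$ that reduce to the generic point of this projective space. They come from the components on which $\bar\pi$ is dominant. So $\Sigma_\nu$ is finite and supports the curvature measure of $\mathcal L^{\rm HT}_\Lambda$. It is stable under prime-to-$p$ Hecke correspondences.

**Lemma 4.1.** *Let $\varsigma$ be a real section whose divisor reduces into a hyperplane $H$, and put $u=-\log\|\varsigma\|_{\rm HT}$. If $z$ does not reduce into $H$, then $u(z)$ lies between the minimum and the maximum of $u$ on the points of $\Sigma_\nu$ in the connected component of $z$.*

*Proof.* The bundle $\mathcal L_\Lambda^{\rm HT}$ is ample on the generic fibre and semiample on the special fibre. By Witaszek's theorem [Wi], it is semiample. Let $\mathcal X^*$ be the normal model to which it contracts. The components of its special fibre correspond to $\Sigma_\nu$, and $\bar\pi$ is constant on the fibres of the contraction.

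Near the reduction of $z$, the divisor of $\varsigma$ on $\mathcal X^*$ is therefore a vertical $\mathbb R$-Cartier divisor, with multiplicities given by $u|_{\Sigma_\nu}$. Subtract the multiple of the fibre given by the minimum. The result is effective, and stays effective on the valuation ring of $z$. The upper bound is proved in the same way. ∎

**Lemma 4.2.** *For $z,z'\in\Sigma_\nu$, there are infinitely many places $v_1$ of $F$, split in $E$, such that a Hecke correspondence at $v_1$ links $z$ to $z'$.*

*Proof.* We follow the uniformization argument of [RZ, Chapter 6].

*Step 1: the $p$-divisible groups are isomorphic.* Both points lie over the Gauss point of projective space. Lift them to points of the full tower, over a complete algebraically closed field $C'$, with the same Hodge–Tate line $\ell$. Let $A,A'$ be the corresponding abelian schemes over $O_{C'}$.

The Hodge–Tate filtration is $\ell$ at $\tau$ and $\ell^\perp$ at $\bar\tau$. At the other embeddings it is forced by the signature. By [SW1, Theorem B], the level structures thus give an isomorphism $\beta_p:A[p^\infty]\cong A'[p^\infty]$ preserving all structures. They also give an isometry $\beta^p$ of prime-to-$p$ Tate modules.

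*Step 2: each $A[w'^\infty]$, for $w'\mid p$, is isoclinic.* For $w'\nmid v$ this follows from the signature. For $w'=w$, use the classification of vector bundles on the Fargues–Fontaine curve of $E_w$ [FF]. The line $\ell$ lies in no $E_w$-rational hyperplane. So the degree one modification of $V_w\otimes\mathcal O$ along $\ell$ has no trivial quotient, and is the stable bundle $\mathcal O(1/m)$.

Up to a twist by a line bundle, the bundle of $A[w^\infty]$ is this bundle if $v$ splits, and a subsheaf of degree zero otherwise. Such a subsheaf is semistable, since a proper subbundle of positive degree would have slope greater than $1/m$. The place $\bar w$ follows by duality.

*Step 3: homomorphisms.* Spread out the reductions $\bar A,\bar A'$ over a smooth variety over a finite field, with constant Newton polygons. Let $l\neq p$. The Frobenius eigenvalues on $\operatorname{Hom}_E(V_l\bar A,V_l\bar A')$ have absolute value one at every place, by Step 2. So they are roots of unity, and they equal $1$ after adding level $l^2$.

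Frobenius is semisimple, so the monodromy is trivial by Chebotarev. By the theorem of Tate, Zarhin and Mori, $\operatorname{Hom}^0_E(\bar A,\bar A')$ has $E$-dimension $m^2$. Its elements lift uniquely to quasi-homomorphisms over each $O_{C'}/p^N$. By [SW1, Theorem A] and a dimension count, its $p$-adic completion is the whole space of $E$-linear quasi-homomorphisms between the $p$-divisible groups over $O_{C'}/p^N$.

*Step 4: approximation.* The $E$-linear quasi-isogenies preserving the polarizations form a torsor under a unitary group $I$ over $F$. It has real points by positivity, and it has the finite adelic point $\beta=(\beta_p,\beta^p)$. By the Hasse principle it has an $F$-point.

Let $U\subset I(\mathbb A_{F,f})$ be compact open. The quotient $E^1\backslash\mathbb A^1_{E,f}/\det U$ is finite. By Hilbert 90 and Chebotarev, each class is represented at infinitely many split places $v_1$. For almost all of these, strong approximation for $I^{\rm der}$ gives a rational point $\alpha\in\beta\,U\,I(F_{v_1})$.

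Choose $U$ so small that $\alpha$ preserves the level structure away from $v_1$ and is an isomorphism of $p$-divisible groups over $O_{C'}/p^N$. Here we view the level structure at $p$ as a tuple of torsion sections. Then a Hecke translate $z''$ of $z$ at $v_1$ is congruent to $z'$ modulo $p^N$ in the moduli scheme of such data.

Both $z''$ and $z'$ lie over the finite subset $\Sigma_\nu$ of a Hausdorff space. If $N$ was chosen large enough, they have the same image there. ∎

## 5. The induction

**Proposition 5.1.** *Let $V$ be admissible of rank $m\ge3$. Let $W_1,W_2\subset V$ be admissible of ranks $r_1,r_2\ge2$, possibly equal to $V$. Suppose that $\delta$ has a constant value $\delta_{r_i-1}$ on admissible spaces of rank $r_i-1$. Then*
$$\delta(W_1)-\delta_{r_1-1}=\delta(W_2)-\delta_{r_2-1}.$$

We apply (2.1) with the same section on $X_{W_1}$ and on $X_{W_2}$. Below, $W$ is either subspace, $r$ is its rank, and $Y=X_W$. Write $x=x'+x''$ according to $V=W\oplus W^\perp$.

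### 5.1. The sections

Fix $\Lambda$ and let $S=\{p\le b\}$. Take $b$ so large that, outside $S$, the field $E$ is unramified and $\Lambda,\Lambda_{W_1},\Lambda_{W_2}$ are self-dual. Take $K$ hyperspecial outside $S$ and as in Section 4 at $S$. Give $L$ the Hodge–Tate metrics above $S$ and the metrics of $\bar{\mathcal L}_\Lambda$ elsewhere.

Let $\Upsilon_k^S$ be the second line of (1.2) with the Euler factors above $S$ removed. By Theorem B,
$$h(Y)=\delta(W)+\log N(\det\Lambda_W)+\sum_{k\le r}\Upsilon_k^S.\tag{5.1}$$

Choose $x_0\in\Lambda^\vee$ such that both ideals $\langle\Lambda_{W_i},x_0\rangle$ are prime to $S$. This is possible because a vector space is not the union of two proper subspaces. Let $\varphi=\otimes_p\varphi_p$, where $\varphi_p$ is the characteristic function of $x_0+p\Lambda_p^\vee$ for $p\in S$, and of $\Lambda_p$ otherwise.

For totally positive $t\in F$, let $Z(t,\varphi)$ be Kudla's divisor. It parametrizes $x\in\operatorname{Hom}^0_E(A_0,A)$ of norm $t$, with weight $\varphi(x)$. It meets $Y$ properly, since $x'\ne0$ on the support of $\varphi$.

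The generating series of these divisors in $\operatorname{Pic}(X)\otimes\mathbb C$ is a Hilbert modular form of parallel weight $m$. Its constant terms at all cusps are multiples of $L$ [Li, Theorem 3.5]. Modulo $L$ it is therefore a cusp form with values in a finite-dimensional space, and its coefficients are $O(N(t)^{m/2})$.

Fix a nonzero function $\varrho\ge0$ in $C_c^\infty(\mathbb R_{>0}^d)$. For large $T$ we obtain a relation
$$\sum_tc_T(t)\,Z(t,\varphi)=a_TL\quad\text{in }\operatorname{Pic}(X)\otimes\mathbb R.\tag{5.2}$$
Here $c_T(t)=\varrho(t/T)$, except for corrections of size $O(T^{d(m/2+1)})$ at a fixed finite set of $t$. We shall see that $a_T\asymp T^{dm}$. Since $m\ge3$, the corrections are smaller than $a_T$ by a power of $T$. They contribute $o(1)$ to every formula below.

By Lemma 4.2, there is a finite product $\mathsf T$ of spherical Hecke averaging operators at split places with the following property: for every $\nu$ above $S$, all transition probabilities of $\mathsf T$ on $\Sigma_\nu$ are positive. We can choose the set $S'$ of their residue characteristics disjoint from $S$, with $\sum_{p\in S'}(\log p)/p\le1/b$.

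Put $\varphi_j=\mathsf T^j\varphi$. Then (5.2) also holds for $\varphi_j$. Let $\varsigma_{T,0}$ be a real section with divisor $a_T^{-1}\sum c_T(t)Z(t,\varphi)$. Let $\varsigma=\varsigma_{T,j}$ be its multiplicative average under $\mathsf T^j$, so that
$$\operatorname{div}\varsigma=a_T^{-1}\sum_tc_T(t)Z(t,\varphi_j).$$
We will let $T\to\infty$, then $j\to\infty$, and then $b\to\infty$.

### 5.2. An averaging lemma

Let $\mu_t=dx'/dq$ be the measure on the adelic quadric $q(x')=t$ in $W$ induced by Tamagawa measures. For $\Psi=\Psi_\infty\Psi_f$, put
$$\mathsf S_T(\Psi)=T^{-dm}\sum_{x''\in W^\perp}\sum_{t\in F^\times}\int_{q(x')=t}\Psi_\infty(x/\sqrt T)\,\Psi_f(x)\,d\mu_t(x').$$
This also makes sense if $W_\infty$ is replaced by a Hermitian space of another signature. Put $\mathfrak c(x')=\langle\Lambda_W,x'\rangle$, and let $p_v$ be the residue characteristic of $v$.

**Lemma 5.2.** *Suppose that $J(t,x'')=\int_{q(x')=t}\Psi_\infty$ is bounded, compactly supported and almost everywhere continuous. Let $\Psi_f$ be one of*
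$$\varphi_j,\qquad\varphi_j\log N\mathfrak c(x'),\qquad\varphi_j\sum_{v\mid q(x'),\ p_v>b}\frac{\log p_v}{p_v}.$$
*Then $\mathsf S_T(\Psi)\to\int\Psi\,dx$ as $T\to\infty$.*

*Proof.* Let $J_f$ be the fibre integral of $\Psi_f$. By homogeneity,
$$\mathsf S_T(\Psi)=T^{-d(1+m-r)}\sum_{t,x''}J(t/T,x''/\sqrt T)\,J_f(t,x'').$$
At a good place, the density of an integer $t$ for a self-dual lattice of rank $r$ is
$$L_v(r,\eta^r)^{-1}\sum_{i=0}^{\operatorname{ord}_vt}\big(\eta^r(v)Nv^{1-r}\big)^i.$$
At every finite place, fibre integrals of Schwartz functions are continuous because $r\ge2$. So for $\Psi_f=\varphi_j$,
$$J_f(t,x'')=J_0(t,x'')\sum_{\mathfrak a\mid t}\eta^r(\mathfrak a)N\mathfrak a^{1-r},$$
where $J_0$ is continuous with compact support and $\mathfrak a$ is prime to a fixed finite set.

For each $\mathfrak a$ we get a convergent Riemann sum. An ideal $\mathfrak a$ has $O(T^d/N\mathfrak a)$ nonzero elements all of whose conjugates are $O(T)$. Hence the term of $\mathfrak a$ is $O(N\mathfrak a^{-r})$, uniformly in $T$, and dominated convergence applies.

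Expand the other two functions as sums over the conditions $\mathfrak P^i\mid\mathfrak c(x')$ and $v\mid q(x')$. The preceding argument applies to each term. The same count, with homogeneity in the first case, bounds these terms uniformly in $T$ by
$$O(N\mathfrak P^{-ir}\log N\mathfrak P)\qquad\text{and}\qquad O\Big(\frac{\log p_v}{p_vNv}\Big).$$
Both bounds are summable. ∎

We use the Siegel–Weil formula [We] for the anisotropic space $W$ in two forms.

- The average of $\sum_{x'\in W,\,q(x')=t}\Psi(g^{-1}x')$ over the adelic quotient of $\mathrm U(W)$ is $\int\Psi\,d\mu_t$.
- For totally positive $t$, the special divisor $Z(x')$ of $Y$ has degree $c_YN(t)^{r-1}\mu_{t,f}(K_Wx')$. Here $K_W$ is the level of $Y$, and $c_Y>0$ is independent of $t$ and $x'$ (compare [Ku]).

The factor $N(t)^{r-1}$ is proportional to the volume of a sphere in a totally definite space. So sums over the components of $\operatorname{div}\varsigma|_Y$, weighted by degree, are of the form $\mathsf S_T$ with $W_\infty$ totally definite.

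It follows that $a_T\asymp T^{dm}$. It also follows that the normalized sums, for the functions in Lemma 5.2, converge to expectations $\mathbb E$ for the probability measure proportional to
$$\varrho(q(x_\infty))\,\varphi_j(x_f)\,dx\qquad\text{on }(\mathbb C^m)^d\times V_f.\tag{5.3}$$
This measure does not depend on $W$.

### 5.3. The height of the divisor

In this subsection, constants in $O(\cdot)$ depend only on $E$ and $m$.

Let $q(x')=t$. The divisor $Z(x')$ is the image of the Shimura variety of an admissible space of rank $r-1$, with adelic lattice $\Lambda_W\cap x'^\perp$. Orthogonal projection onto the line of $x'$ gives
$$\det(\Lambda_W\cap x'^\perp)=t\,\det(\Lambda_W)\,N_{E/F}\mathfrak c(x')^{-1}.$$

Above $S$, the restricted metric is the Hodge–Tate metric of this lattice. At primes $p\notin S\cup S'$ where $t$ is a unit, the lattice is an orthogonal summand, and the restricted metric is its Hodge metric.

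At each remaining prime, replace the restricted metric first by the Hodge–Tate metric and then by the Hodge metric of the smaller lattice. The first change compares two semipositive metrics, so it alters the height by $O((\log p)/p)$, by Theorem B(2). The second does the same, by Theorem B(4). Therefore
$$\begin{aligned}h(Z(x'))={}&\delta_{r-1}+\log N(\det\Lambda_W)+\sum_{k<r}\Upsilon^S_k+\log Nt-\log N\mathfrak c(x')\\&+O\Big(\frac1b+\sum_{v\mid t,\ p_v>b}\frac{\log p_v}{p_v}\Big).\end{aligned}\tag{5.4}$$

We now average (5.4), using Lemma 5.2.

* **The error term.** Outside $S\cup S'$, the probability of $v\mid q(x')$ is $O(1/Nv)$. So the error term has expectation $O(1/b)$.
* **The content.** At a place $w$ not above $S$, the distribution of $x_w$ is invariant under $\mathrm{GL}(\Lambda_w)$. At the auxiliary places this holds because they are split. Hence
$$0\le\mathbb E\log N\mathfrak c(x')-\mathbb E\log N\langle\Lambda,x\rangle\le\sum_{w\nmid S}\frac{\log Nw}{Nw^r-1}=O(1/b).$$
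* **The norm.** At each real place, $q(x')/q(x)$ has the beta distribution with parameters $(r,m-r)$, or equals $1$ if $r=m$. Thus
$$\mathbb E\log Nq(x'_\infty)=\mathbb E\log Nq(x_\infty)+d\psi(r)-d\psi(m).$$
The lemma applies here because $N(t)^{r-1}\log Nt$ is bounded on bounded sets.

By (1.2), $\Upsilon_r^S$ equals $d\psi(r)+O(1/b)$ plus a constant independent of $r$. Subtracting the average of (5.4) from (5.1), the terms $d\psi(r)$ cancel. As $T\to\infty$ we obtain
$$h(Y)-h(\operatorname{div}\varsigma|_Y)=\delta(W)-\delta_{r-1}-d\log T+C_{b,j}+O(1/b)+o(1),\tag{5.5}$$
where $C_{b,j}$ is the same for $W_1$ and $W_2$.

### 5.4. The local integrals

We show that the integrals in (2.1) are asymptotically the same for $W_1$ and $W_2$. The determinant map of $\mathrm U(W)$ is surjective, so $\mu_{Y,\nu}$ gives equal mass to all geometric components of $X$. Locally constant functions on $X$ can therefore be ignored.

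**Finite places outside $S$.** Here $X$ and $Y$ have smooth projective models. We claim that the closure of $Z(t,\varphi_j)$ contains the image of no component of the special fibre of $Y$.

Otherwise there would be a nonzero $E$-linear quasi-homomorphism $A_0\to A_W$ at a geometric generic point of that fibre. It is nonzero because $x'\neq0$ at the primes of $S$. Its Tate realization would be fixed by an open subgroup of the geometric fundamental group of the fibre. By specialization of fundamental groups, it would be fixed by an arithmetic subgroup of $\mathrm{SU}(W)$. This contradicts Borel's density theorem, since $r\ge2$.

The vertical part of $\operatorname{div}\varsigma$ on the smooth model of $X$ is a multiple of the fibre on each connected component. So on the supports of both measures, $u_\nu$ agrees with one locally constant function. The two integrals are equal.

**Places above $S$.** For $j=0$, the function $u_\nu|_{\Sigma_\nu}$ is bounded modulo locally constant functions, uniformly in $T$. To see this, pull back to a regular projective alteration of a model, with an ample bundle $\mathcal H$. Up to a bounded multiple of fixed divisors, the horizontal part of $\operatorname{div}\varsigma$ is effective of bounded degree. So its intersections with the cycles $\mathcal H^{n-1}\cdot C_i$ are bounded, where $C_i$ runs over the fibre components. The same then holds for the vertical part. By Zariski's lemma, these numbers determine the vertical part up to multiples of connected fibres.

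For general $j$, the function $u_\nu$ is obtained from this one by applying $\mathsf T^j$. A stochastic matrix with positive entries contracts oscillation. So $u_\nu|_{\Sigma_\nu}$ is within $O_b(\rho^j)$ of a locally constant function, for some $\rho<1$, uniformly in $T$.

On $Z(t,\varphi_j)$, the Hodge–Tate line is orthogonal to a vector in $x_0+p\Lambda_p^\vee$. Hence $\operatorname{div}\varsigma$ reduces into the hyperplane $\langle\cdot,x_0\rangle=0$. The support of $\mu_{Y,\nu}$ reduces to the generic point of the projective space of $\Lambda_W$. By the choice of $x_0$, that point is not in this hyperplane. By Lemma 4.1, the two integrals differ by $O_b(\rho^j)$.

**Archimedean places.** At each complex embedding, the moduli description uniformizes $X$, $Y$ and the special divisors by the corresponding nearby Hermitian spaces. We keep the letters $V$ and $W$.

Choose a compactly supported function $\chi$ on $[0,\infty)$ such that $\chi(y)+\frac12\log y$ is smooth. For a negative line $z$, put $R(x,z)=|\langle x,z\rangle|^2/|q(z)|$. Then
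$$g_T(z,g)=\sum_{x\in V}\varrho(q(x)/T)\,\chi(R(x,z)/T)\,\varphi_j(g^{-1}x)$$
is a Green function for $\sum_t\varrho(t/T)Z(t,\varphi_j)$.

Its curvature has the form $\sum_x\varphi_j(g^{-1}x)\,\Omega(x/\sqrt T,z)$, where $\Omega$ is smooth and compactly supported in $x$. After division by $T^{dm}$, this is a Riemann sum. It converges uniformly to an invariant $(1,1)$-form, which must be a multiple of $c_1(\bar L)$. Comparing cohomology classes, the curvature of $g_T/a_T$ converges uniformly to $c_1(\bar L)$.

Add fixed Green functions for the correction terms in (5.2). The smooth function $u_\nu-g_T/a_T$ then has Laplacian tending uniformly to zero. So it is within $o(1)$ of a locally constant function.

By Siegel–Weil, the main term of $\int g_T\,d\mu_{Y,\nu}$ is $T^{dm}\mathsf S_T(\Psi)$, where
$$\Psi_f=\varphi_j,\qquad\Psi_\infty(x)=\varrho(q(x))\chi(R(x,z_0))$$
for a negative line $z_0$ in $W_\infty$. The hypothesis of Lemma 5.2 holds. Indeed, at the indefinite place the fibre integral of $\chi(R)$ is a multiple of $\int_{y>\max(0,-t)}(t+y)^{r-2}\chi(y)\,dy$. The limit $\int\Psi\,dx$ is independent of $z_0$ and of $W$. Thus the two integrals of $u_\nu$ differ by $o(1)$.

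### 5.5. Conclusion

By (2.1), (5.5) and §5.4, the two sides of Proposition 5.1 differ by
$$O(1/b)+O_b(\rho^j)+o(1).$$
Letting $T$, $j$ and $b$ tend to infinity in that order proves the proposition. ∎

## 6. Ranks one and two

### 6.1. Rank one

For an abelian variety $A$ with CM by $O_E$ and $\sigma$ in its type, let $\mathcal W(A,\sigma)$ be the dual of $\operatorname{Lie}(\mathcal A)^\sigma$. Yuan and Zhang metrize
$$\mathcal N(A,\sigma)=\mathcal W(A,\sigma)\otimes\mathcal W(A^\vee,\bar\sigma)$$
by the Hodge pairing. When $m=1$, the types of $A_\Lambda$ and $A_0$ differ only at $\tau,\bar\tau$. Their formula for such a nearby pair [YZ, §§1.2–1.3] is
$$\frac1{[E':E]}\widehat{\deg}\big(\bar{\mathcal N}(A_\Lambda,\tau)\otimes\bar{\mathcal N}(A_0,\bar\tau)\big)=-4\frac{L_f'}{L_f}(0,\eta)-2\log d_{E/F}=2\Upsilon_1.$$

Two of the four factors form $\mathcal W(A_\Lambda,\tau)\otimes\mathcal W(A_0^\vee,\tau)=\mathcal L_\Lambda$. For the other two, conjugate the $E$-actions on the dual varieties. The polarizations then identify $A_0^\vee$ with $\mathfrak a\otimes A_0$ and $A_\Lambda^\vee$ with $\mathfrak a\otimes A_{\Lambda^\vee}$, for one ideal $\mathfrak a$. This ideal cancels, so these two factors form $\mathcal L_{\Lambda^\vee}$.

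Under these identifications, the product of the Hodge pairings is the metric of $L^2$. Hence
$$h(X,\bar{\mathcal L}_\Lambda)+h(X,\bar{\mathcal L}_{\Lambda^\vee})=2\Upsilon_1.$$
Since $\det\Lambda^\vee=(\det\Lambda)^{-1}$, Corollary 3.3 gives $\delta=0$ in rank one.

### 6.2. Rank two

By Landherr's theorem, any two admissible planes embed in a common admissible space of rank three. Proposition 5.1 therefore shows that $\delta$ has a constant value $\delta_2$ in rank two.

Let $B$ be the quaternion algebra over $F$ that is split at $\tau$ and ramified at the other real places, with the following finite ramification. If $d$ is odd, there is none. If $d$ is even, it consists of one place $v_0\mid p_0$ inert in $E$. Write $\doteq$ for equality when $d$ is odd, and for equality modulo $\mathbb Q\log p_0$ when $d$ is even.

Choose a maximal order $O_B\supset O_E$. Take $V=B$ as a left $E$-space, with $q=\operatorname{Nrd}$ and $\Lambda=O_B$. Let $W=E^\perp$. Then $\mathrm{SU}(V)=B^1$, acting on the right. For $v\ne v_0$,
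$$\Lambda_v=\operatorname{End}_{O_{F_v}}(O_{E,v})=O_{E,v}\otimes_{O_{F_v}}T_v,$$
where $T_v$ is the standard representation of $O_{B,v}^1$. The sublattice $\Lambda_{W,v}$ is generated by complex conjugation. From this and the discriminant of the trace form,
$$\log N(\det\Lambda)\doteq-\log d_{E/F},\qquad\log N(\det\Lambda_W)\doteq0.\tag{6.1}$$

Let $Y$ be the curve over $\bar{\mathbb Q}$ uniformized by a small congruence subgroup of $O_B^1$. It covers a component of $X_V$ and a component of the Shimura curve of $B$. Let $P\in Y$ be the CM point defined by $W$.

Let $\bar{\mathcal L}_B$ be the pullback of the Hodge bundle of the quaternionic curve of maximal level. In our normalization, [Yu, Theorem 1.1] and [YZ, Theorem 1.7] give
$$h(Y,\bar{\mathcal L}_B)\doteq-4\frac{\zeta_F'}{\zeta_F}(-1)-2d,\qquad h(P,\bar{\mathcal L}_B)\doteq-2\frac{L_f'}{L_f}(0,\eta)-\log d_{E/F}.\tag{6.2}$$
On $Y$ there is an isomorphism $L^2\cong\Omega^1_Y=L_B$.

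**Lemma 6.1.** *At every place not above $v_0$, this isomorphism has constant norm for the metrics of $\bar{\mathcal L}_\Lambda^2$ and $\bar{\mathcal L}_B$. At these places we also have $\mathcal L_\Lambda|_P=\mathcal L_{\Lambda_W}$.*

*Proof.* At a complex place, both curvatures are the same multiple of the hyperbolic volume form.

Let $\nu\mid w\mid v\ne v_0$ be finite. We may replace $Y$ by a cover. Consider the connected quaternionic curve with level maximal at $v$ and small elsewhere. By Carayol [Ca, §§1.4, 6], it has a smooth projective model over the integers of $\breve F_v$. This model carries a strict $v$-divisible $O_{F_v}$-module $\mathcal G$ of dimension one and height two, with geometric Tate module $T_v$. The bundle $\mathcal L_B$ is pulled back from this model.

The geometric monodromy on $T_v[1/p]$ is absolutely irreducible. So the arithmetic local systems $V_wA$ and $E_w\otimes T\mathcal G$ differ by a character of the Galois group of the base field. At every classical point, their Hodge–Tate lines in $T_v\otimes C$ are therefore equal: each is the line of larger Hodge–Tate weight. If $v$ is nonsplit, the line at $\bar\tau$ is the same one, because a line in a symplectic plane is its own orthogonal.

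Let $G'$ be the $p$-divisible group over $O_C$ with Tate module $O_{E_w}$ whose type is the $w$-part of $\Phi\setminus\{\bar\tau\}$. By Fargues' theorem [SW2, Theorems 14.1.1, 14.4.1], a finite free Breuil–Kisin–Fargues module is determined by its Tate module and its $B_{\rm dR}^+$-lattice. For a $p$-divisible group, that lattice is given by the Hodge–Tate filtration. Hence at classical points
$$M(\mathcal A_\Lambda[w^\infty])=M(G')\otimes_{O_{F_v}\otimes A_{\inf}}M(\mathcal G).\tag{6.3}$$

So the lattices $\mathcal K_0$ attached to the two groups differ by a constant. By (3.4), which holds for $\mathcal G$ with the same proof, $\mathcal L_\Lambda^{-1}$ and $\operatorname{Lie}\mathcal G$ are isomorphic on the special fibre of a large model.

Both $\operatorname{Lie}\mathcal G$ and $\mathcal L_B$ come from the smooth model. Thus $\mathcal L_\Lambda^2\otimes\mathcal L_B^{-1}$ has degree zero on every vertical curve. By Zariski's lemma it is a multiple of the fibre, which proves the first assertion.

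At $P$, the Hodge–Tate line is stable under the right action of $O_{E,v}$, and $T_v$ is free of rank one for this action. So $M(\mathcal G_P)$ is free of rank one over $O_{E,v}\otimes A_{\inf}$. By (6.3),
$$M(\mathcal A_\Lambda[w^\infty])=g(\Lambda_w\otimes A_{\inf}),$$
where $g$ is a product of left and right multiplications by elements of $E\otimes A_{\inf}[1/\mu]$. In particular $g$ preserves $W$ and $W^\perp$.

Fargues' theorem identifies $g(\Lambda_{W,w}\otimes A_{\inf})$ with the module of $\mathcal A_{\Lambda_W}[w^\infty]$. Thus the intersection of $\mathcal K_0$ with $W\otimes_\tau C$ is the lattice $\mathcal K_0$ for $\Lambda_W$. Now apply (3.4). ∎

The quantity $h(Y)-2h(P)$ is unchanged when the metrics are multiplied by constants. Changes of models above $v_0$ contribute rational multiples of $\log p_0$. By Lemma 6.1 and (6.2),
$$\begin{aligned}h(Y,\bar{\mathcal L}_\Lambda)-2h(P,\bar{\mathcal L}_{\Lambda_W})&\doteq\tfrac12h(Y,\bar{\mathcal L}_B)-h(P,\bar{\mathcal L}_B)\\&\doteq\Upsilon_2-\Upsilon_1-\log d_{E/F}.\end{aligned}$$
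By Corollary 3.3, §6.1 and (6.1), the left side is also $\doteq\delta_2+\Upsilon_2-\Upsilon_1-\log d_{E/F}$. Hence $\delta_2\doteq0$.

If $d$ is even, vary $p_0$, as in [G2]. Logarithms of distinct primes are linearly independent over $\mathbb Q$, so $\delta_2=0$ in all cases.

### 6.3. Proof of Theorem A

Let $V$ have rank $m\ge3$, and suppose that $\delta=0$ in smaller ranks. Apply Proposition 5.1 with $W_1=V$ and with $W_2$ an admissible plane. It gives $\delta(V)=0$. This proves (1.3) in every rank. Corollary 3.3 then gives (1.1) and the statement about components. ∎
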